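\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\title{Fourier decay in non-conformal analytic systems with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove power Fourier decay for every Gibbs measure of a real-analytic iterated
function system in $\R^d$, provided that the attractor lies in no analytic hypersurface
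and the system does not factor onto a system of similarities. No conformality,
separation, domination or algebraic structure is assumed. Applications include
non-conformal planar repellers, self-affine measures with strongly irreducible
non-conformal linear parts, and limit sets of Zariski dense contracting systems in the
flag varieties of all real semisimple groups. The proof combines a flattening theorem
for polynomial phases with an entropy argument which turns concentration of the phases
into a similarity factor. It uses neither sum-product estimates nor spectral gaps for
twisted transfer operators.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of the main results}

A measure $\mu$ on $\R^d$ has \emph{power Fourier decay} if
$\widehat\mu(\xi)=\int e^{i\xi\cdot x}\,d\mu(x)$ is $O(|\xi|^{-\beta})$ for some
$\beta>0$. For measures generated by a dynamical system, one expects that only linear
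structure can prevent this; see the survey \cite{Sa}. On the line the expectation has
been confirmed. After \cite{JS,BD,SS}, Algom, Rodriguez Hertz and Wang \cite{ARW1} and
Baker and Sahlsten \cite{BS} proved power decay for $C^2$ systems that are not conjugate
to linear ones, with arbitrary overlaps. Leclerc, Paukkonen and Sahlsten \cite{LPS}
reached parabolic and $C^{1+\alpha}$ systems by a symbolic argument that avoids spectral
gaps. In higher dimensions there is a corresponding theory for conformal systems
\cite{LNP,Le1,ARW2,BKS}.

A typical system in dimension $d\ge2$ is neither conformal nor linear. Its cylinders are
thin and bent, so a phase cannot be linearised on them, and its derivative cocycle is
not additive. The non-conformal results that we know all use additional structure. They
concern Furstenberg measures of split groups \cite{Li}, self-affine measures \cite{LS},
certain carpets \cite{BKS}, area-preserving surface diffeomorphisms \cite{Le2} and skew
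products \cite{LR}. (Forthcoming work of Avila, Lyubich and Zhang is cited in
\cite{LPS}; we have not seen it.)

In this paper we treat general analytic systems in every dimension. If the attractor
lies in no analytic hypersurface, then the only possible obstruction to power Fourier
decay is a factor consisting of similarities (Theorem~\ref{thm:main}). Even when such a
factor is present, decay holds outside a sparse set of frequencies
(Theorem~\ref{thm:flat}). We then give applications to planar systems, self-affine
measures and flag varieties (Theorems~\ref{thm:plane}--\ref{thm:flag}).

\subsection{Similarity factors and power Fourier decay}\label{sec:setting}

Fix a finite directed graph which is strongly connected and aperiodic. Each vertex $i$
carries a compact convex set $B_i\subset\R^d$ with non-empty interior. Each edge $e$
from $i$ to $j$ carries an injective map $g_e:B_j\to B_i$, real-analytic near $B_j$,
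such that $Dg_e$ is invertible and $\|Dg_e\|<1$ on $B_j$. We call $\Phi=\{g_e\}$ an
\emph{analytic IFS}. An ordinary IFS is the case of one vertex. The images of the maps
may overlap in any way.

A \emph{word} is a finite path $w=e_1\cdots e_n$, and
$g_w=g_{e_1}\circ\cdots\circ g_{e_n}$. A \emph{loop} is a non-empty word that ends where
it starts. Let $\Sigma_i$ be the set of infinite paths starting at $i$, let
$\pi:\Sigma_i\to B_i$ be the coding map, and let $X_i=\pi(\Sigma_i)$ be the attractor.
Let $\nu$ be the Gibbs measure of a H\"older potential on $\bigcup_i\Sigma_i$. We call
$\mu=\pi_*\nu(\,\cdot\mid\Sigma_i)$ a \emph{Gibbs measure} of $\Phi$. This includes all
stationary measures $\mu=\sum p_e(g_e)_*\mu$ with positive weights.

We say that $\Phi$ is \emph{non-degenerate} if, for each $i$, no non-zero analytic
function on $B_i$ vanishes on $X_i$.

\begin{definition}
A \emph{similarity factor} of $\Phi$ consists of an integer $l\ge1$ and, for each vertex
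$i$, a finite non-empty set $\cV_i$ of $l$-dimensional Euclidean spaces of analytic
functions on $B_i$ modulo constants. For every edge $e$ from $i$ to $j$, composition
with $g_e$ is required to induce a bijection $\cV_i\to\cV_j$ and to be a similarity on
each member of $\cV_i$.
\end{definition}

Orthonormal bases of these spaces give non-constant analytic maps $h_V:B_i\to\R^l$ with
$h_V\circ g_e=S\circ h_{V'}$, where $V'$ is the image of $V$ and $S$ is a similarity of
$\R^l$. So a similarity factor is an analytic semi-conjugacy onto a graph-directed
self-similar system. Its absence is the analogue of the condition ``not conjugate to
linear'' on the line.

\begin{thm}\label{thm:main}
Let $\Phi$ be a non-degenerate analytic IFS with no similarity factor, and let $\mu$ be
a Gibbs measure of $\Phi$ on $X_i$. There are $\beta>0$ and $r\in\mathbb N$ such that,
for every $A\ge1$,
\[
\Big|\int\chi\,e^{i\lambda\psi}\,d\mu\Big|\le C_A\,\lambda^{-\beta},\qquad\lambda\ge1,
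\]
for all $\chi,\psi:B_i\to\R$ with $\|\chi\|_{C^1}\le A$, $\|\psi\|_{C^r}\le A$ and
$\inf_{X_i}|d\psi|\ge1/A$. In particular $\mu$ has power Fourier decay, and so does its
image under any $C^r$ diffeomorphism.
\end{thm}

The hypothesis on factors cannot be dropped. For a skew product over the middle-third
Cantor system, $\widehat\mu$ need not tend to zero. Which self-similar measures have
power decay is a Diophantine question that we do not address. Nor do we treat non-linear
phases in the presence of a similarity factor, which is done on the line in
\cite{ACWW,BB}. The following statement needs no hypothesis on factors.

\begin{thm}\label{thm:flat}
Let $\mu$ be a Gibbs measure of a non-degenerate analytic IFS. For every $\eps>0$ there
is $\beta>0$ such that, for large $\lambda$, the set
$\{|\xi|\le\lambda:|\widehat\mu(\xi)|>\lambda^{-\beta}\}$ can be covered by
$\lambda^\eps$ unit balls.
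\end{thm}

Khalil \cite{Kh} proved such flattening for measures which do not concentrate near
hyperplanes inside small round balls. A non-conformal measure may well concentrate in
this way, so we work with cylinders instead.

The proof of Theorem~\ref{thm:main} has two parts, following the scheme of Kaufman
\cite{Ka} and of Baker, Khalil and Sahlsten \cite{BKS}. The first is a version of
Theorem~\ref{thm:flat} for polynomial phases of any fixed degree. It combines a
cancellation lemma in the style of Dolgopyat \cite{Do} and Dyatlov and Jin \cite{DJ}
with an Erd\H{o}s--Kahane count \cite{PSS}. Taylor expansions of high order were also
used to handle non-conformality in \cite{TZ,Le2}. The new point here is a bound, obtained
from Wronskians, on sudden drops in the size of a polynomial along nested cylinders.

The second part shows that the random phases $\psi\circ g_w$ are spread out at an
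exponentially small scale. If they are not, a limiting argument produces probability
measures on a sphere of analytic functions that are respected by every map of the
system. This is a large deviation form of the invariance principle of Ledrappier
\cite{Led} and Avila and Viana \cite{AV}. An argument of Furstenberg \cite{Fu} then
yields a similarity factor. Both parts use compactness, so $\beta$ is not effective.

\subsection{Planar systems and repellers}

In the plane, both hypotheses of Theorem~\ref{thm:main} can be checked at two periodic
points. The \emph{multipliers} of a loop $w$ are the eigenvalues of $Dg_w$ at the fixed
point of $g_w$.

\begin{thm}\label{thm:plane}
Let $\Phi$ be an analytic IFS in $\R^2$ whose attractors $X_i$ are not single points.
Suppose that one loop has multipliers $se^{\pm i\alpha}$ with $\alpha/\pi$ irrational,
and that another has multipliers of different moduli. Then the conclusion of
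Theorem~\ref{thm:main} holds for every Gibbs measure of $\Phi$.
\end{thm}

By means of Markov partitions, Theorem~\ref{thm:main} also applies to equilibrium states
of analytic expanding maps and mixing repellers, whenever the inverse branches satisfy
its hypotheses.

\subsection{Self-affine measures}

Let $g_a(x)=A_ax+b_a$ be finitely many invertible affine contractions of $\R^d$, and let
$\Gamma$ be the group generated by the $A_a$. Li and Sahlsten \cite{LS} proved that
$\widehat\mu(\xi)\to0$ for self-affine measures with non-trivial attractor when $\Gamma$
is proximal and strongly irreducible. They obtained a power rate when the Zariski closure
of $\Gamma$ is connected and split, or when $d\le3$. We need neither splitness nor
proximality.

\begin{thm}\label{thm:affine}
Suppose that the attractor lies in no affine hyperplane. Suppose also that there is no
finite non-empty family of non-zero subspaces of $\R^d$, each with an inner product,
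which the transposes $A_a^{\mathsf T}$ permute by similarities. Then every Gibbs measure
has power Fourier decay.

In particular this holds if the attractor is not a point, $\Gamma$ is strongly
irreducible, and the image of $\Gamma$ in $\mathrm{PGL}_d(\R)$ is unbounded.
\end{thm}

\subsection{Limit sets in flag varieties}

Let $G$ be the group of real points of a connected semisimple real algebraic group, and
let $P$ be a proper parabolic subgroup.

\begin{thm}\label{thm:flag}
Let $\Phi$ be an analytic IFS whose sets $B_i$ lie in analytic charts of $G/P$ and whose
maps are restrictions of elements of $G$. Suppose that the loops at some vertex give a
Zariski dense subsemigroup of $G$. Then the conclusion of Theorem~\ref{thm:main} holds
for every Gibbs measure of $\Phi$.
\end{thm}

For Furstenberg measures of split groups, Li \cite{Li} proved power decay without our
contraction hypothesis. Real hyperbolic Schottky groups are covered by
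\cite{BD,LNP,BKS}. Theorem~\ref{thm:flag} also applies, for example, to
$\mathrm{SU}(n,1)$ and to $\mathrm{SL}_n(\C)$ regarded as a real group. For these groups
the action is in general not conformal and the group is not split.

\subsection*{Organisation of the article}
Section~\ref{sec:prelim} introduces the spaces of phases and proves the bound on sudden
drops. Section~\ref{sec:flat} proves flattening and Theorem~\ref{thm:flat}. In
Section~\ref{sec:reduction} we reduce Theorem~\ref{thm:main} to a non-concentration
estimate, which is proved in Section~\ref{sec:nonconc}.
Sections~\ref{sec:plane}--\ref{sec:flag} contain the applications.

\section{Spaces of phases and volume bounds}\label{sec:prelim}

Until the end of Section~\ref{sec:nonconc}, $\Phi$ is a non-degenerate analytic IFS.
After rescaling, every $B_i$ has diameter at most $1$.

\subsection{Composition operators}

Let $\Omega_i$ be a small neighbourhood of $B_i$ in $\C^d$, of the same radius for all
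$i$. If the radius is small enough, each $g_e$ is holomorphic near
$\overline{\Omega_j}$, satisfies $\|Dg_e\|\le\kappa<1$ there, and maps $\Omega_j$ into a
compact subset of $\Omega_i$.

Let $\cH_i$ be the space of holomorphic functions on $\Omega_i$, modulo constants, which
are real on $B_i$ and whose differential extends continuously to the closure. It is a
separable real Banach space with norm $\|F\|=\sup_{\Omega_i}|dF|$. For a word $w$ from
$i$ to $j$ put
\[
T_w:\cH_i\to\cH_j,\qquad T_wF=F\circ g_w,\qquad\|F\|_w=\|T_wF\|.
\]
Each $T_e$ is injective and has norm at most $\kappa$. It is compact by Montel's theorem.

For $x\in B_i$ let $J^K_xF=(\partial^\alpha F(x))_{1\le|\alpha|\le K}$. Composition with
a local diffeomorphism acts invertibly on these jets. Together with Cauchy's estimates,
this gives constants $C_K\ge1$ such that
\begin{equation}\label{eq:jets}
|J^K_xF|\le C_K\|F\|,\qquad|J^K_x(T_wF)|\ge e^{-C_K|w|}\,|J^K_{g_w(x)}F|.
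\end{equation}
A non-zero $F$ has a non-zero jet at every point. Applying \eqref{eq:jets} at the fixed
point of a loop $w$ gives
\begin{equation}\label{eq:loop}
\liminf_{n\to\infty}\|T_w^nF\|^{1/n}>0\qquad\text{for every }F\ne0.
\end{equation}

For $t\ge1$ let $\cC(t)$ be the set of unit vectors in the closure of
$\{T_eF:\|F\|\le t,\ e\text{ an edge}\}$. It is a compact subset of the disjoint union of
the $\cH_j$. By non-degeneracy there is $\delta(t)>0$ such that
\begin{equation}\label{eq:osc}
\osc_{X_j}F\ge\delta(t)\qquad\text{for all }F\in\cC(t)\cap\cH_j.
\end{equation}

\subsection{Symbolic coding and Gibbs measures}

Let $\sigma$ be the shift. For a word $w$ ending at $j$, let $[w]$ be its cylinder, and
let $\nu_w$ be the law of $\sigma^{|w|}\omega$ given $\omega\in[w]$. We regard the vertex
$j$ as a word of length zero, so that $\nu_j=\nu(\,\cdot\mid\Sigma_j)$.

Give $\Sigma_j$ the metric $\theta^{n}$, where $n$ is the length of the longest common
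prefix. We choose $\theta\in[\kappa,1)$ so that the potential is Lipschitz. The norm
$\|a\|_\theta=\sup|a|+\Lip(a)$ is submultiplicative, and $\Lip(F\circ\pi)\le\|F\|$. We
use the following standard properties of Gibbs measures \cite{Bo,PP}.

\begin{enumerate}
\item[(G1)] The densities $d\nu_w/d\nu_j$ and their reciprocals are bounded in
$\|\cdot\|_\theta$, uniformly in $w$. Hence $\nu[wv]\le C\nu[w]\nu[v]$, and
$\nu_w[e]\ge p_0>0$ for every edge $e$ that can follow $w$.
\item[(G2)] Let $\widehat\nu$ be the two-sided extension of $\nu$. Write
$\omega^-=(\omega_n)_{n\le0}$ and $\omega^+=(\omega_n)_{n\ge1}$. Given the vertex between
$\omega_0$ and $\omega_1$, the measure $\widehat\nu$ is equivalent to the product of the
laws of $\omega^-$ and $\omega^+$.
\item[(G3)] The probability that $\omega_1=e$, given the preceding $m$ edges, converges
uniformly as $m\to\infty$ to a continuous function $p^+(e\mid\omega^-)$. The probability
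that $\omega_0=e$, given the following $m$ edges, converges in the same way to
$p^-(e\mid\omega^+)$. The measure $\widehat\nu$ is the only shift-invariant measure with
conditional probabilities $p^-$.
\end{enumerate}

\subsection{Absence of sudden drops}

Fix $k\ge1$. Let $E$ be the space of real polynomials of degree at most $k$, modulo
constants, and let $q=\dim E\ge k$. For an infinite path $\omega$ we write $\omega|n$ for
its prefix of length $n$, and $\|P\|_n=\|P\|_{\omega|n}$. Put
\[
V_n=\log\operatorname{vol}\{P\in E:\|P\|_n\le1\},\qquad\Delta_n=V_n-V_{n-1}\ge0.
\]
We say that the time $n\ge1$, or the word $\omega|n$, is \emph{$R$-tempered} if
$\Delta_n\le R$.

\begin{lem}\label{lem:convex}
Let $n\le n'$ and $\Delta=V_{n'}-V_n$. Then $\|P\|_n\le qe^\Delta\|P\|_{n'}$ for all
$P\in E$. Moreover, a subset of $E$ of $\|\cdot\|_{n'}$-diameter at most $s$ is a union
of at most $5^qe^\Delta$ sets of $\|\cdot\|_n$-diameter at most $s$.
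\end{lem}

\begin{proof}
Let $K\subset K'$ be the two unit balls. If $P\in K'$ and $\|P\|_n=t$, then the convex
hull of $K$ and $\pm P$ has volume at least $(t/q)\operatorname{vol}K$. This proves the
first claim. For the second, take a maximal $s/2$-separated subset for $\|\cdot\|_n$. The
translates of $\frac s4K$ centred at its points have disjoint interiors and lie in one
translate of $\frac{5s}4K'$.
\end{proof}

In particular, if $w$ is $R$-tempered, then the unit sphere of $T_wE$ lies in
$\cC(qe^R)$. The next proposition says that, along most paths, the times which are not
tempered account for only a small part of the growth of $V_n$.

\begin{prop}\label{prop:drops}
For every $\eps>0$ there are $R\ge1$ and $c>0$ such that, for large $N$,
\[
\nu\Big\{\omega:\sum_{n\le N}\Delta_n\mathbf 1_{\{\Delta_n>R\}}>\eps N\Big\}\le e^{-cN}.
\]
\end{prop}

\begin{proof}
Write $J_x=J_x^q$ and $x_n=\pi(\sigma^n\omega)$. For a parameter $\delta>0$, call $n$
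\emph{regular} if $|J_{x_n}F|\ge\delta\|F\|$ for all $F\in T_{\omega|n}E$. If $n$ is
regular and $n'\ge n$, then \eqref{eq:jets} gives
$\|P\|_{n'}\ge\delta C_q^{-1}e^{-C_q(n'-n)}\|P\|_n$. Therefore
\begin{equation}\label{eq:gap}
V_{n'}-V_n\le qC_q(n'-n)+q\log(C_q/\delta).
\end{equation}
Since $q\ge k$, the time $0$ is regular whenever $\delta$ is below a fixed constant. So
$V_N-V_0\le C'N$, with $C'$ independent of $\omega$ and $\eps$. Let $\eps_0>0$ and
$R_0=C'/\eps_0$. Along every path, at most $\eps_0N$ of the times $1,\dots,N$ fail to be
$R_0$-tempered.

\emph{A tempered time has a definite chance of being regular.} Let $W\subset\cH_j$ have a
basis $F_1,\dots,F_q$. The analytic functions $1,F_1,\dots,F_q$ are linearly independent.
By the generalised Wronskian criterion \cite{BoDu}, some maximal minor of the matrix of
their partial derivatives of order at most $q$ is not identically zero. By
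non-degeneracy, this minor is non-zero at some $x\in X_j$. Then $J_x$ is injective on
$W$. A lower bound for $J_x$ on $W$ persists for nearby spaces and nearby points.

The $q$-dimensional spaces whose unit spheres lie in $\cC(qe^{R_0})$ form a compact set.
Hence we can fix $\delta>0$ and $L_0$ with the following property. Every $R_0$-tempered
word $w$ has a continuation $v$ of length $L_0$ such that the time $|w|$ is regular for
all $\omega\in[wv]$.

\emph{Regular times leave few long gaps.} Divide the times $1,\dots,N$ into blocks of
length $\ell$, ignoring an incomplete last block. Call a block \emph{rich} if at least
half of its times are $R_0$-tempered. At most $2\eps_0N/\ell$ blocks are not rich. In a
rich block, a greedy choice gives at least $\ell/(2L_0)-1$ tempered stopping times that
are $L_0$ apart and at least $L_0$ from the end. Each is followed by its continuation $v$
with conditional probability at least $p_0^{L_0}$.

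Take $\ell$ so large that $(1-p_0^{L_0})^{\ell/(2L_0)-1}\le\eps_0$ and
$\ell\ge\log(C_q/\delta)$. Given the earlier blocks, a block is then rich with all these
trials failing with probability at most $\eps_0$. By Azuma's inequality, outside a set of
measure $e^{-cN}$ at most $4\eps_0N/\ell$ blocks contain no regular time.

For such a path, cut $[0,N]$ at the regular times. An interval of length greater than
$4\ell$ is at least half filled by blocks with no regular time. So these long intervals
have total length at most $8\eps_0N$. By \eqref{eq:gap}, the total increase of $V_n$ over
them is at most $16qC_q\eps_0N$. On every other interval the increase is at most
$R:=5qC_q\ell$, so it contains no $n$ with $\Delta_n>R$. It remains to take
$\eps_0=\eps/(16qC_q)$.
\end{proof}

\section{Flattening for polynomial phases}\label{sec:flat}

\subsection{Oscillatory integrals with amplitudes}

Let $w$ be a word from $i$ to $j$. For $F\in\cH_i$ and $a:\Sigma_j\to\C$ put
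\[
I_w(F,a)=\int e^{iF(g_w(\pi\omega))}a(\omega)\,d\nu_w(\omega),\qquad
\cN_w(F)=\sup_{\|a\|_\theta\le1}|I_w(F,a)|\le1.
\]
Here we fix a representative of $F$; the number $\cN_w(F)$ does not depend on it. Let
$\E_v$ denote the average over the words $v$ of a given length that can follow $w$, with
weights $\nu_w[v]$. With $a^v(\omega)=a(v\omega)$ we have
\[
I_w(F,a)=\E_vI_{wv}(F,a^v),\qquad\Lip(a^v)\le\theta^{|v|}\Lip(a).
\]
These relations, (G1) and submultiplicativity give
\begin{align}
\cN_w(F)&\le\E_v\,\cN_{wv}(F),\label{eq:N1}\\
\cN_{wv}(F)&\le C\,\cN_v(T_wF),\label{eq:N2}\\
\cN_w(F')&\le(1+\|F'-F\|_w)\,\cN_w(F).\label{eq:N3}
\end{align}

\subsection{A cancellation lemma}

Given $L\ge1$ and $\gamma\in(0,1)$, we say that $P\in E$ is \emph{resonant at $w$} if
\[
\cN_w(P)^2>(1-\gamma)\,\E_v\,\cN_{wv}(P)^2,\qquad|v|=L.
\]

\begin{lem}\label{lem:cancel}
For every $R$ there is $L$ with the following property. For every $s\in(0,1)$ there is
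$\gamma>0$ such that, if $P_1$ and $P_2$ are resonant at an $R$-tempered word $w$, then
$\|P_1-P_2\|_w\notin[s,1]$.
\end{lem}

\begin{proof}
Let $\delta=\delta(qe^R)$ be as in \eqref{eq:osc}, and choose $L\ge1$ with
$\kappa^L\le\delta/16$. Below, $o(1)$ refers to $\gamma\to0$ with $L$ fixed, uniformly in
$w$ and in the polynomials.

Suppose that $P$ is resonant at $w$, and put $S^2=\E_v\cN_{wv}(P)^2$. Then $S>0$ by
\eqref{eq:N1}. Choose $a$ with $\|a\|_\theta\le1$ and $|I_w(P,a)|^2>(1-\gamma)S^2$. Since
\[
|I_w(P,a)|\le\big(\sup|a|+\theta^L\Lip(a)\big)S,
\]
we have $\Lip(a)=o(1)$ and $\sup|a|=1-o(1)$. So $a$ is $o(1)$-close in $\|\cdot\|_\theta$
to a constant of modulus one, and $z=I_w(P,1)$ satisfies $|z|=(1-o(1))S$. Next,
\[
\E_v|I_{wv}(P,1)-z|^2=\E_v|I_{wv}(P,1)|^2-|z|^2\le S^2-|z|^2=o(1)S^2.
\]
Every $v$ has weight at least $p_0^L$, so $I_{wv}(P,1)=z+o(1)S$ for every $v$. In
particular $\cN_{wv}(P)\ge(1-o(1))S$ for every $v$. These numbers have quadratic mean
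$S$. We conclude that, for every $v$,
\begin{equation}\label{eq:aligned}
I_{wv}(P,1)=z+o(1)S,\qquad\cN_{wv}(P)=(1+o(1))S.
\end{equation}

Now let $P_1,P_2$ be resonant, with corresponding numbers $z_1,S_1$ and $z_2,S_2$. We may
assume that $S_1\ge S_2$. Put $\eta=(P_2-P_1)\circ g_w$, and suppose that
$t=\|\eta\|\in[s,1]$. By \eqref{eq:osc} there are points $y_1,y_2$ of the attractor with
\[
\delta t\le\eta(y_1)-\eta(y_2)\le1.
\]
For $l=1,2$ let $v_l$ be the first $L$ edges of a coding of $y_l$. The amplitude
\[
a_l=\exp\big(i\eta\circ g_{v_l}\circ\pi-i\eta(y_l)\big)-1
\]
has $\|a_l\|_\theta\le2\kappa^Lt$, and
$I_{wv_l}(P_2,1)=e^{i\eta(y_l)}I_{wv_l}(P_1,1+a_l)$. By \eqref{eq:aligned},
\[
|z_2-e^{i\eta(y_l)}z_1|\le(2\kappa^Lt+o(1))S_1,\qquad l=1,2.
\]
Since $|e^{i\eta(y_1)}-e^{i\eta(y_2)}|\ge\delta t/2$, subtracting gives
$\delta t/2\le4\kappa^Lt+o(1)$. Thus $\delta s/4\le o(1)$, which is false for small
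$\gamma$.
\end{proof}

\subsection{Counting the resonant phases}

\begin{prop}\label{prop:flat}
Let $k\ge1$ and $\eps>0$. There is $c>0$ such that the following holds for large $N$ and
all $0\le m\le N$. For each word $v$ of length $m$, let $\rho_v$ be a measure of mass at
most $1$ on $\{P\in E:\|P\|\le\kappa^{-N}\}$. Suppose that $\rho_v$ gives mass at most
$\alpha$ to every set of $\|\cdot\|_v$-diameter at most $1$. Then
\[
\sum_{|v|=m}\nu[v]\int\cN_v(P)^2\,d\rho_v(P)\le e^{-cN}+e^{\eps N}\alpha.
\]
\end{prop}

\begin{proof}
Choose $\eps_1>0$ with $2\eps_1(1+q\log5)\le\eps/2$. Let $R$ be given by
Proposition~\ref{prop:drops} for $\eps_1$. Let $L$ and $\gamma$ be given by
Lemma~\ref{lem:cancel} for $R$ and $s=e^{-2RL}/q$. From now on, tempered means
$R$-tempered.

Along a path $\omega$, \emph{select} times in $[m,N]$ as follows. Take the first tempered
time, then the first tempered time at least $L$ later, and so on. These are stopping
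times. Let $Z(\omega,P)$ be the number of selected times $n$ for which $P$ is not
resonant at $\omega|n$. At a selected time we use the definition of resonance, and
elsewhere we use \eqref{eq:N1} and Jensen's inequality. Since $\cN\le1$, backward
induction gives
\begin{equation}\label{eq:product}
\cN_v(P)^2\le\E\big[(1-\gamma)^{Z(\omega,P)}\mid\omega\in[v]\big].
\end{equation}

Fix a path $\omega$ outside the exceptional set of Proposition~\ref{prop:drops}. We claim
that, for a small $\eps_2>0$ independent of $\omega$, the set
\[
\mathcal B(\omega)=\{P\in E:\|P\|_N\le1,\ Z(\omega,P)\le\eps_2N\}
\]
is a union of at most $e^{\eps N}$ sets of $\|\cdot\|_m$-diameter at most $1$.

Cut $[m,N]$ at the selected times into intervals $(n,n']$. Each interval contains at most
$L$ tempered times, and these contribute at most $RL$ to $V_{n'}-V_n$. Call the interval
\emph{steep} if $V_{n'}-V_n>2RL$. In a steep interval at least half of the increase comes
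from times that are not tempered. So the total increase over the steep intervals is at
most $2\eps_1N$, and there are at most $2\eps_1N$ of them.

First divide $\mathcal B(\omega)$ into classes, according to the set of selected times at
which $P$ is not resonant. There are at most $\sum_{l\le\eps_2N}\binom{N+1}{l}$ classes.
Cover one class by $O(1)$ sets of $\|\cdot\|_N$-diameter at most $s$, and pass through
the intervals from right to left. Suppose that we have reached $(n,n']$, with sets of
$\|\cdot\|_{n'}$-diameter at most $s$.
\begin{itemize}
\item If $n$ is selected, the class is resonant at $\omega|n$ and the interval is not
steep, then each set has $\|\cdot\|_n$-diameter at most $qe^{2RL}s=1$ by
Lemma~\ref{lem:convex}. By Lemma~\ref{lem:cancel} this diameter is in fact at most $s$.
We keep the same sets.
\item Otherwise we use Lemma~\ref{lem:convex} to divide each set into at most
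$5^qe^{V_{n'}-V_n}$ sets of $\|\cdot\|_n$-diameter at most $s$.
\end{itemize}
The second case occurs for the steep intervals, and for at most $\eps_2N+1$ others. So
the logarithm of the total number of sets is at most
\[
O(1)+2\eps_1N(1+q\log5)+(\eps_2N+1)(2RL+q\log5)+\log\sum_{l\le\eps_2N}\binom{N+1}{l}.
\]
For small $\eps_2$ and large $N$ this is at most $\eps N$, which proves the claim.

If $\|P\|\le\kappa^{-N}$, then $\|P\|_N\le1$. By \eqref{eq:product} and Fubini's theorem,
the sum in the proposition is therefore at most
\[
\iint(1-\gamma)^{Z(\omega,P)}\,d\rho_{\omega|m}(P)\,d\nu(\omega)
\le e^{-c'N}+(1-\gamma)^{\eps_2N}+e^{\eps N}\alpha,
\]
where the first term accounts for the exceptional paths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Take a maximal subset of the set in the theorem whose points are more than $1$ apart, and
let $M$ be its size. Apply Proposition~\ref{prop:flat} with $k=1$, $m=0$,
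$N=\lceil\log\lambda/|\log\kappa|\rceil$ and a parameter $\eps'$. At the vertex $i$ we
use the uniform measure on the corresponding $M$ linear functions, and at the other
vertices we use the zero measure. This gives
\[
\nu(\Sigma_i)\lambda^{-2\beta}\le e^{-cN}+e^{\eps'N}/M.
\]
Choosing first $\eps'$ and then $\beta$ small, we get $M\le\lambda^\eps$.
\end{proof}

\section{Reduction to non-concentration of the phases}\label{sec:reduction}

The hypothesis on factors enters only through the following estimate, whose proof is
postponed to Section~\ref{sec:nonconc}.

\begin{prop}\label{prop:nonconc}
Suppose that $\Phi$ has no similarity factor. For every $D>0$ there are $\Lambda,c_1>0$
such that the following holds for large $n$. Let $F\in\cH_j$ satisfy $\|F\|\le1$, and
$\|T_uF\|\ge e^{-Dn}$ for all words $u$ of length $n$ starting at $j$. Then, for every
vertex $j'$ and every $H\in\cH_{j'}$,
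\[
\sum_u\nu[u]\,\mathbf 1\{\|T_uF-H\|\le e^{-\Lambda n}\}\le e^{-c_1n},
\]
where $u$ runs over the words of length $n$ from $j$ to $j'$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D=2\log\max_e\sup\|(Dg_e)^{-1}\|+1$, and let $\Lambda$ and $c_1$ be given by
Proposition~\ref{prop:nonconc}. Choose $r\ge2$ with $\kappa^{r-1}e^\Lambda<1$. We may
assume that $\lambda$ is large in terms of $A$. Define $n$ by
\[
2e^{\Lambda n}\le\lambda<2e^{\Lambda(n+1)}.
\]

\emph{Step 1: reduction to an analytic phase.} Split the integral over the cylinders
$[u_0]$ of length $n$, and let $j$ be the last vertex of $u_0$. Let $\widetilde\psi$ be
the Taylor polynomial of $\psi$ of degree $r-1$ at a point of $g_{u_0}(X_j)$.On $g_{u_0}(B_j)$ we have $\lambda|d\psi-d\widetilde\psi|\le1$ and
$|d\widetilde\psi|\ge1/(2A)$. So $F=\widetilde\psi\circ g_{u_0}$ satisfies the hypotheses
of Proposition~\ref{prop:nonconc}. The functions $\chi$ and
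$e^{i\lambda(\psi-\widetilde\psi)}$, composed with $g_{u_0}\circ\pi$, are amplitudes of
bounded norm, and so is $d\nu_{u_0}/d\nu_j$. It is therefore enough to show that
$\cN_j(\lambda F)$ is exponentially small in $n$.

\emph{Step 2: reduction to polynomial phases.} Choose $\tau\in(0,1)$ with
$p_0^{-\tau}\le e^{c_1/2}$, and then $k$ with $\kappa^{k\tau}e^\Lambda<1$. Put
$m=\lfloor\tau n\rfloor$. Write a word of length $n$ starting at $j$ as $wv$, with
$|v|=m$. Let $P_{w,v}$ be the Taylor polynomial of degree $k$ of $\lambda T_wF$ at a real
point of the image of $g_v$. The complex image of $g_v$ has diameter $O(\kappa^m)$, so
Cauchy's estimates give
\begin{equation}\label{eq:taylor}
\|P_{w,v}\|\le C\lambda,\qquad\|\lambda T_wF-P_{w,v}\|_v\le C\lambda\kappa^{km}\le1.
\end{equation}
Put $\rho_v=\sum_w\nu[w]\delta_{P_{w,v}}$. By \eqref{eq:N1}--\eqref{eq:N3} and (G1),
\begin{equation}\label{eq:reduced}
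\cN_j(\lambda F)\le C\sum_{|v|=m}\nu[v]\int\cN_v(P)\,d\rho_v(P).
\end{equation}

\emph{Step 3: applying the two estimates.} Fix $v$ and $Q\in E$. If
$\|P_{w,v}-Q\|_v\le1$, then \eqref{eq:taylor} gives
\[
\|T_{wv}F-\lambda^{-1}T_vQ\|\le2/\lambda\le e^{-\Lambda n}.
\]
We have $\nu[w]\le p_0^{-m}\nu[wv]$. So, by Proposition~\ref{prop:nonconc}, the measure
$\rho_v$ gives mass at most $\alpha=e^{-c_1n/2}$ to each set of $\|\cdot\|_v$-diameter at
most $1$.

Let $M=\lceil2\Lambda/|\log\kappa|\rceil$ and $N=Mn$, so that
$\|P_{w,v}\|\le\kappa^{-N}$ for large $n$. Apply Proposition~\ref{prop:flat} with
$\eps=c_1/(4M)$. By the Cauchy--Schwarz inequality, the right side of \eqref{eq:reduced}
is at most $C(e^{-cN}+e^{-c_1n/4})^{1/2}$. This is $O(\lambda^{-\beta})$ for some
$\beta>0$ that does not depend on $A$.
\end{proof}

\section{Proof of the non-concentration estimate}\label{sec:nonconc}

We assume that Proposition~\ref{prop:nonconc} fails for some $D$, and construct a
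similarity factor. For every integer $t\ge2$ there are then $n\ge t$, a function $F$ as
in the proposition, and a set $S$ of words of length $n$ with common endpoints, such that
\begin{equation}\label{eq:S}
\nu(S)\ge e^{-n/t},\qquad\|T_uF-T_{u'}F\|\le2e^{-tn}\quad(u,u'\in S).
\end{equation}
We suppress the dependence of $n$, $F$ and $S$ on $t$.

\subsection{A stationary limit}

Let $u=u_1\cdots u_n$ have the law $Q=\nu(\,\cdot\mid S)$. Let $m$ be uniform in
$\{1,\dots,n-1\}$ and independent of $u$. Put
\[
F_m=T_{u|m}F,\qquad Y=F_m/\|F_m\|.
\]
Extend $u$ to a two-sided path by fixed tails. Let $\omega$ be this path, indexed so that
$\omega_0=u_m$ and $\omega_1=u_{m+1}$.

The numbers $\log(\|F_{m-1}\|/\|F_m\|)$ are non-negative, and their sum is at most $Dn$.
Hence $Y\in\cC(e^R)$ with probability at least $1-2D/R$, for every $R>0$. So the laws of
$(Y,\omega)$ are tight. Pass to a weak limit along a subsequence $t\to\infty$, and denote
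the limiting pair again by $(Y,\omega)$.

Since $T_e$ is injective, the map $\overline T_eY=T_eY/\|T_eY\|$ between unit spheres is
continuous and injective. The limit law is invariant under
\[
(Y,\omega)\longmapsto(\overline T_{\omega_1}Y,\sigma\omega),
\]
because replacing $m$ by $m+1$ changes the law before the limit by $O(1/n)$.

\begin{lem}\label{lem:cond}
In the limit, for every edge $e$,
\[
\mathbb P(\omega_1=e\mid Y,\omega^-)=p^+(e\mid\omega^-),\qquad
\mathbb P(\omega_0=e\mid Y,\omega^+)=p^-(e\mid\omega^+).
\]
\end{lem}

\begin{proof}
The relative entropy of $Q$ with respect to the law of $\nu$ on words of length $n$ is
$-\log\nu(S)\le n/t$. Expand it by the chain rule, once from the left and once from the
right. By Pinsker's inequality and (G3), as $t\to\infty$,
\begin{align}
\E\,\big|Q(u_{m+1}=e\mid u_1\cdots u_m)-p^+(e\mid\omega^-)\big|&\to0,\label{eq:fwd}\\
\E\,\big|Q(u_m=e\mid u_{m+1}\cdots u_n)-p^-(e\mid\omega^+)\big|&\to0.\label{eq:bwd}
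\end{align}
Given $m$, the vector $Y$ is a function of $u_1\cdots u_m$. So \eqref{eq:fwd} shows that
\[
\E\big[h(Y,\omega^-)\,(\mathbf 1_{\{\omega_1=e\}}-p^+(e\mid\omega^-))\big]\to0
\]
for every bounded Lipschitz function $h$. This proves the first identity.

For the second identity we show that $Y$ is almost a function of the suffix
$v=u_{m+1}\cdots u_n$. Given $m$ and $v$, draw a conditionally independent copy $u'$ of
$u$. Define $F'_m$ and $Y'$ from $u'$ as before. Then $Y'$ has the same law as $Y$.

Let $x$ be a real point in the image of $g_v$. By \eqref{eq:jets} and \eqref{eq:S}, for
each fixed $K$,
\[
|J^K_x(F_m-F'_m)|\le2C_Ke^{(C_K-t)n}=o(e^{-Dn}).
\]
Both $\|F_m\|$ and $\|F_m'\|$ are at least $e^{-Dn}$. If, say, $\|F'_m\|\le\|F_m\|$, it
follows that $J^K_x(Y-bY')\to0$, where $b=\|F'_m\|/\|F_m\|\in[0,1]$.

Suppose that $Y$ and $Y'$ stay in a fixed compact set $\cC(e^R)$. At any limit point of
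$(Y,Y',b,x)$, all jets of $Y-bY'$ vanish at $x$. By analyticity $Y=bY'$. Both vectors
have norm one, so $Y=Y'$. Together with tightness, this shows that $\|Y-Y'\|\to0$ in
probability.

We may therefore replace $Y$ by $Y'$ in
\[
\E\big[h(Y,\omega^+)\,(\mathbf 1_{\{\omega_0=e\}}-p^-(e\mid\omega^+))\big],
\]
with an error tending to zero. Given $m$ and $v$, the vector $Y'$ is independent of
$u_m$. So the new expression tends to zero by \eqref{eq:bwd}.
\end{proof}

\subsection{Invariant measures on spheres of phases}

\begin{lem}\label{lem:invariant}
There are probability measures $\eta_i$ on the unit spheres of the $\cH_i$ such that
$(\overline T_e)_*\eta_i=\eta_j$ for every edge $e$ from $i$ to $j$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cond} and (G3), the path $\omega$ has law $\widehat\nu$. Put $Y_0=Y$
and $Y_l=\overline T_{\omega_l}Y_{l-1}$. By invariance, Lemma~\ref{lem:cond} holds for
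each pair $(Y_l,\sigma^l\omega)$. By injectivity, $Y_{l'}$ and $Y_l$ determine each other
once the edges between the times $l'$ and $l$ are known.

We can therefore iterate the first identity of Lemma~\ref{lem:cond}. It shows that, given
$(Y,\omega^-)$, the future has its $\widehat\nu$-conditional law given $\omega^-$.
Iterating the second identity shows the same for $\omega_l,\dots,\omega_1$ given
$(Y_l,\omega_{l+1},\omega_{l+2},\dots)$. Shifting back and letting $l\to\infty$, we see
that, given $(Y,\omega^+)$, the past has its $\widehat\nu$-conditional law given
$\omega^+$.

Thus the conditional law $\eta_\omega$ of $Y$ given $\omega$ agrees almost surely with a
function of $\omega^-$, and also with a function of $\omega^+$. By (G2) it depends only
on the vertex $i$ between $\omega_0$ and $\omega_1$; call it $\eta_i$. Invariance gives
$(\overline T_{\omega_1})_*\eta_\omega=\eta_{\sigma\omega}$ almost surely. Every edge has
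positive probability, so the lemma follows.
\end{proof}

\subsection{Construction of the similarity factor}

We first show that $\eta_i$ gives positive mass to a finite-dimensional subspace. Let $w$
be a loop at $i$. The operator $T=T_w$ is compact, and its normalisation $\overline T$
preserves $\eta_i$. For $s>0$ which is not the modulus of an eigenvalue, write
$\cH_i=W_s\oplus W_s'$. Here $W_s$ is the finite-dimensional spectral subspace belonging
to the eigenvalues of modulus greater than $s$, and $T$ has spectral radius less than $s$
on $W_s'$.

By \eqref{eq:loop}, a unit vector $Y$ does not lie in $W'_s$ when $s$ is small. The
$W_s'$-component of $\overline T^{\,n}Y$ then tends to zero. By Poincar\'e recurrence,
$\eta_i$-almost every $Y$ is a limit point of its own orbit, and so lies in some $W_s$.
There are only countably many spaces $W_s$, so one of them has positive mass.

We finish with Furstenberg's argument \cite{Fu}. Let $l$ be the least dimension of a
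subspace that has positive mass for some $\eta_i$. Two different subspaces of dimension
$l$ meet in a null set. So among all subspaces of dimension $l$, at all vertices, there
is a largest mass, and it is attained finitely often. Let $\cV_i$ be the set of
subspaces of $\cH_i$ that attain it.

If $e$ goes from $i$ to $j$, then $\eta_j(T_eV)=\eta_i(V)$ by injectivity. So $T_e$
embeds $\cV_i$ in $\cV_j$. Since the graph is strongly connected, all the $\cV_i$ are
non-empty and these embeddings are bijections.

For $V\in\cV_i$, let $\eta_V$ be the measure on the projective space of $V$ induced by
$\eta_i$. It gives no mass to proper subspaces, so its stabiliser in $\mathrm{PGL}(V)$ is
compact. Indeed, otherwise there would be representatives converging to a non-zero
singular map, and $\eta_V$ would be carried by the image of that map. Hence $V$ has an
inner product for which the stabiliser acts by similarities.

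Call two of our spaces equivalent if a linear isomorphism carries one of the measures to
the other. Choose such an inner product on one space of each class, and transport it to
the others by such isomorphisms. Every $T_e:V\to T_eV$ carries $\eta_V$ to $\eta_{T_eV}$,
and is therefore a similarity. So the $\cV_i$ form a similarity factor. This
contradiction proves Proposition~\ref{prop:nonconc}, and completes the proof of
Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:plane} on planar systems}\label{sec:plane}

Here and in Section~\ref{sec:flag} it is enough to check non-degeneracy at one vertex
$i$. Indeed, if $F\ne0$ vanishes on $X_j$ and $w$ goes from $j$ to $i$, then
$F\circ g_w\ne0$ vanishes on $X_i$.

Let $u$ be the loop with multipliers $se^{\pm i\alpha}$, let $i$ be its vertex, and let
$x_u$ be the fixed point of $g_u$. Take $x\in X_i\setminus\{x_u\}$. The directions of the
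non-zero vectors $g_u^n(x)-x_u$ accumulate on a non-empty closed set which is invariant
under $Dg_u(x_u)$. Since $\alpha/\pi$ is irrational, this set contains every direction.
If an analytic function $F\ne0$ vanished on $X_i$, its lowest non-zero homogeneous Taylor
term at $x_u$ would vanish in all these directions, which is impossible. So $\Phi$ is
non-degenerate.

Suppose that there is a similarity factor. For $V\in\cV_j$ and $x\in X_j$ put
$d_xV=\{dF(x):F\in V\}$. Let $b$ be the largest dimension of such a space. By
non-degeneracy $b\in\{1,2\}$. For some $V$ the value $b$ is attained on an open subset of
the attractor, and hence on some $g_w(X_{j'})$. Then $T_wV$ has rank $b$ at every point
of $X_{j'}$, and the same holds for its further images. So at each vertex some member of
the factor has rank $b$ at every point of the attractor.

Let $w$ be any loop, let $x$ be its fixed point, and let $V$ be such a member at its
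vertex. Some power $T_w^n$ maps $V$ to itself by a similarity. The evaluation map
$V\to d_xV$ intertwines $T_w^n$ with the transpose of $Dg_w(x)^n$. So this transpose has
an invariant subspace of dimension $b$ on which all eigenvalues have the same modulus.
The first loop of the theorem excludes $b=1$, and the second excludes $b=2$. Hence
Theorem~\ref{thm:main} applies. \qed

\section{Proof of Theorem~\ref{thm:affine} on self-affine measures}\label{sec:affine}

Take $B$ to be a large ball. We repeat Sections~\ref{sec:prelim}--\ref{sec:nonconc} with
$\cH=E$ equal to the space of linear functionals, so that $k=1$ and
$T_a=A_a^{\mathsf T}$.

Non-degeneracy was used only in \eqref{eq:osc} and in Proposition~\ref{prop:drops}. Now
\eqref{eq:osc} holds because the attractor lies in no hyperplane.
Proposition~\ref{prop:drops} is trivial, because $\Delta_n=-\log|\det A_{\omega_n}|$ is
bounded. In Section~\ref{sec:reduction} we take $\psi(x)=\xi\cdot x/|\xi|$ and
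$\lambda=|\xi|$, and all the Taylor approximations are exact. Section~\ref{sec:nonconc}
produces a similarity factor consisting of spaces of linear functionals, which is
excluded by hypothesis. This proves the first statement.

Now assume the hypotheses of the second statement. The direction of the affine span of
the attractor is non-zero and $\Gamma$-invariant, so it is $\R^d$. The transposed group
is also strongly irreducible. So a finite family of non-zero subspaces permuted by it
consists of $\R^d$ alone. If it acted there by similarities, then $\Gamma$ would be
bounded in $\mathrm{PGL}_d(\R)$. \qed

\section{Proof of Theorem~\ref{thm:flag} on flag varieties}\label{sec:flag}

Let $i$ be the vertex in the statement and let $w$ be a loop at $i$. The element $g_w$ has
an attracting fixed point in $G/P$. It is therefore proximal and also fixes an opposite
flag \cite{Be}. So it acts as a linear contraction in the exponential coordinates of the
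open Bruhat cell centred at the fixed point.

In these coordinates $T_w$ preserves the homogeneous components of a Taylor series. Its
eigenvalues in degree $n$ tend to zero as $n\to\infty$. On a finite-dimensional
$T_w$-invariant space, $T_w$ is injective and so has only non-zero eigenvalues. Hence
every such space of analytic functions, modulo constants, consists of polynomials in
these coordinates. These are rational functions on the complexified flag variety
$\mathcal F$, which is an irreducible projective variety.

By Zariski density, a Zariski closed subset of $\mathcal F$ that every loop at $i$ maps
into itself is invariant under the complexification of $G$. It is therefore empty or
equal to $\mathcal F$. In particular, $X_i$ is Zariski dense in $\mathcal F$.

Suppose that a non-zero analytic function vanishes on $X_i$. For a small enough
$\Omega_i$, the elements of $\cH_i$ that are constant on $X_i$ then form a non-zero
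closed $T_w$-invariant subspace. By \eqref{eq:loop}, whose proof did not use
non-degeneracy, the compact operator $T_w$ has positive spectral radius on it. So it
contains a non-zero finite-dimensional invariant subspace. This gives a non-constant
rational function that is constant on $X_i$ away from its poles, contradicting Zariski
density. Thus $\Phi$ is non-degenerate.

Finally, suppose that there is a similarity factor. The sum $W$ of the spaces in $\cV_i$
is finite-dimensional, and every loop at $i$ maps it onto itself. So it consists of
rational functions, and the union of their polar sets is a proper closed subset of
$\mathcal F$ invariant under these loops. This union must be empty. A rational function
without poles on $\mathcal F$ is constant, so $W=0$, a contradiction. Hence
Theorem~\ref{thm:main} applies. \qed

\begin{thebibliography}{99}

\bibitem{ACWW} A.~Algom, Y.~Chang, M.~Wu and Y.-L.~Wu. Van der Corput and metric theorems
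for geometric progressions for self-similar measures. arXiv:2401.01120.

\bibitem{ARW1} A.~Algom, F.~Rodriguez Hertz and Z.~Wang. Polynomial Fourier decay and a
cocycle version of Dolgopyat's method for self conformal measures. arXiv:2306.01275.

\bibitem{ARW2} A.~Algom, F.~Rodriguez Hertz and Z.~Wang. Spectral gaps and Fourier decay
for self-conformal measures in the plane. Preprint, 2024.

\bibitem{AV} A.~Avila and M.~Viana. Extremal Lyapunov exponents: an invariance principle
and applications. \emph{Invent. Math.} 181 (2010).

\bibitem{BB} S.~Baker and A.~Banaji. Polynomial Fourier decay for fractal measures and
their pushforwards. arXiv:2401.01241.

\bibitem{BKS} S.~Baker, O.~Khalil and T.~Sahlsten. Fourier decay from $L^2$-flattening.
arXiv:2407.16699.

\bibitem{BS} S.~Baker and T.~Sahlsten. Spectral gaps and Fourier dimension for
self-conformal sets with overlaps. arXiv:2306.01389.

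\bibitem{Be} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires.
\emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{BoDu} A.~Bostan and P.~Dumas. Wronskians and linear independence.
\emph{Amer. Math. Monthly} 117 (2010).

\bibitem{BD} J.~Bourgain and S.~Dyatlov. Fourier dimension and spectral gaps for
hyperbolic surfaces. \emph{Geom. Funct. Anal.} 27 (2017).

\bibitem{Bo} R.~Bowen. \emph{Equilibrium states and the ergodic theory of Anosov
diffeomorphisms}. Lecture Notes in Math. 470, Springer, 1975.

\bibitem{Do} D.~Dolgopyat. On decay of correlations in Anosov flows.
\emph{Ann. of Math.} 147 (1998).

\bibitem{DJ} S.~Dyatlov and L.~Jin. Dolgopyat's method and the fractal uncertainty
principle. \emph{Anal. PDE} 11 (2018).

\bibitem{Fu} H.~Furstenberg. Noncommuting random products.
\emph{Trans. Amer. Math. Soc.} 108 (1963).

\bibitem{JS} T.~Jordan and T.~Sahlsten. Fourier transforms of Gibbs measures for the
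Gauss map. \emph{Math. Ann.} 364 (2016).

\bibitem{Ka} R.~Kaufman. On Bernoulli convolutions. \emph{Contemp. Math.} 26 (1984).

\bibitem{Kh} O.~Khalil. Exponential mixing via additive combinatorics. arXiv:2305.00527.

\bibitem{Le1} G.~Leclerc. Julia sets of hyperbolic rational maps have positive Fourier
dimension. \emph{Comm. Math. Phys.} 397 (2023).

\bibitem{Le2} G.~Leclerc. Fourier decay of equilibrium states and the Fibonacci
Hamiltonian. arXiv:2507.23731.

\bibitem{LPS} G.~Leclerc, S.~Paukkonen and T.~Sahlsten. Fourier decay in parabolic
$C^{1+\alpha}$ systems with overlaps. arXiv preprint, 2025.

\bibitem{LR} G.~Leclerc and H.~Ren. Fourier decay of SRB measures for skew products.
arXiv:2609.17743.

\bibitem{Led} F.~Ledrappier. Positivity of the exponent for stationary sequences of
matrices. In \emph{Lyapunov exponents}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{Li} J.~Li. Fourier decay, renewal theorem and spectral gaps for random walks on
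split semisimple Lie groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{LNP} J.~Li, F.~Naud and W.~Pan. Kleinian Schottky groups, Patterson--Sullivan
measures, and Fourier decay. \emph{Duke Math. J.} 170 (2021).

\bibitem{LS} J.~Li and T.~Sahlsten. Fourier transform of self-affine measures.
\emph{Adv. Math.} 374 (2020).

\bibitem{PP} W.~Parry and M.~Pollicott. Zeta functions and the periodic orbit structure
of hyperbolic dynamics. \emph{Ast\'erisque} 187--188 (1990).

\bibitem{PSS} Y.~Peres, W.~Schlag and B.~Solomyak. Sixty years of Bernoulli convolutions.
In \emph{Fractal geometry and stochastics II}, Birkh\"auser, 2000.

\bibitem{Sa} T.~Sahlsten. Fourier transforms and iterated function systems.
arXiv:2311.00585.

\bibitem{SS} T.~Sahlsten and C.~Stevens. Fourier transform and expanding maps on Cantor
sets. \emph{Amer. J. Math.} 146 (2024).

\bibitem{TZ} M.~Tsujii and Z.~Zhang. Smooth mixing Anosov flows in dimension three are
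exponentially mixing. \emph{Ann. of Math.} 197 (2023).

\end{thebibliography}
\end{document}
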